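\documentclass[11pt,oneside]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\def\O{\mathcal{O}}
\def\U{\mathcal{U}}
\def\K{\mathcal{K}}
\def\A{\mathcal{A}}
\def\B{\mathcal{B}}
\def\fB{\mathfrak{B}}
\def\fM{\mathfrak{M}}
\def\fP{\mathfrak{P}}
\def\fS{\mathfrak{S}}
\def\fG{\mathfrak{G}}
\def\fH{\mathfrak{H}}
\def\fX{\mathfrak{X}}
\def\PP{\mathbb{P}}
\def\CC{\mathbb{C}}
\def\RR{\mathbf{R}}
\def\ad{\operatorname{ad}}
\def\Hom{\operatorname{Hom}}
\def\Ext{\operatorname{Ext}}
\def\ctr{\mathbin{\lrcorner}}
\def\wt{\widetilde}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{defin}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{innercustomthm}{Theorem}
\newenvironment{customthm}[1]
 {\renewcommand\theinnercustomthm{#1}\innercustomthm}{\endinnercustomthm}

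\begin{document}

\title{Mukai's program for general curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $C$ be a general curve of genus $g\geq 12$ and let $X$ be the Brill-Noether locus of rank two bundles on $C$ with canonical determinant and at least $k\geq4$ sections. When $\dim X\geq 4$, we prove that all deformations of $X$ come from $C$, and we reconstruct $C$ from $X$. For $k=7$ the locus is a Calabi-Yau variety, so that $M_g$ is birational to a component of the moduli space of polarized Calabi-Yau varieties for every $g\geq12$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $C$ be a smooth complex projective curve of genus $g$. Let $M_C(2,K_C)$ be the moduli space of semistable rank two bundles on $C$ with canonical determinant, and let $M_C(2,K_C,s)$ be the locus where $h^0\geq s+2$. We set
$$
k=s+2,\qquad X=M_C(2,K_C,s),\qquad \rho=3g-3-\binom{k+1}{2}.
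$$
The number $\rho$ is the expected dimension of $X$.

In \cite{Mukai-BN}, Mukai proposed to use these loci as one uses the Jacobian, and to recover geometric objects from them by a second moduli construction. For a general curve of genus $11$, the locus with $k=7$ is a K3 surface, whose Fourier-Mukai transform is the K3 surface containing $C$ \cite{Mukai11}. Arbarello, Bruno and Sernesi \cite{ABS} extended this to general K3 sections of genus $g\equiv3 \bmod 4$, $g\geq15$, and Feyzbakhsh \cite{Fey} treated further genera by wall-crossing. Beyond genus $11$ these theorems concern special curves, and loci of negative expected dimension.

Much less is known for a general curve. Teixidor \cite{Te-Petri} proved the analogue of the Gieseker-Petri theorem, which settles the local structure of $X$. The first global question is whether $X$ is non-empty when $\rho\geq0$, as predicted by Bertram and Feinberg \cite{BF} and by Mukai \cite{Mukai-BN}. For partial answers see \cite{Te-ex}, \cite{LNP}, \cite{Zhang}. The loci with $k=9,10$ have recently been used to show that $M_{16}$ is uniruled \cite{FV} and that $M_{19}$ and $M_{20}$ are of general type \cite{Farkas}.

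In this paper we carry out Mukai's program for the general curve. The object recovered from $X$ is now $C$ itself. The word \emph{general} refers to an explicit Zariski open condition (Definition \ref{general}). Our main result is the following.

\begin{customthm}{\ref{main}}
Let $C$ be a general curve of genus $g\geq12$. Assume that $k\geq4$ and $\rho\geq4$.
\begin{enumerate}
\item The natural map from the Kuranishi space of $C$ to the Kuranishi space of $X$ is an isomorphism. Thus every small deformation of $X$ is the Brill-Noether locus of a deformation of $C$.
\item The abstract variety $X$ determines $C$: if $C'$ is another general curve of genus $g$ and $M_{C'}(2,K_{C'},s)\cong X$, then $C'\cong C$.
\end{enumerate}
\end{customthm}

We also show that the Fourier-Mukai transform of $X$ is $C$. Precisely, the restrictions $\U_x$, $x\in C$, of the Poincar\'e bundle are simple, pairwise non-isomorphic, and have no other deformations (Theorem \ref{FM}). All these statements fail for Mukai's surface, where $\rho=2$. The case $\rho=3$ remains open.

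For the whole moduli space of bundles of odd degree, the corresponding theorems are due to Narasimhan and Ramanan \cite{NR} and to Mumford and Newstead \cite{MN}. For the abelian loci $W_d$, deformations were studied by Lombardi and Tirabassi \cite{LT}.

Seven sections, the number that gives a K3 surface in genus $11$, remain special in every genus.

\begin{customthm}{\ref{CY}}
Let $C$ be a general curve of genus $g\geq12$. Then $M_C(2,K_C,5)$ is a Calabi-Yau variety of dimension $3g-31$. The assignment $C\mapsto M_C(2,K_C,5)$ maps $M_g$ birationally onto an irreducible component of the moduli space of polarized Calabi-Yau varieties.
\end{customthm}

Here a Calabi-Yau variety is a normal projective variety with canonical singularities, trivial canonical sheaf, and $H^q(\O)=0$ for $0<q<\dim$. By \cite{HM}, \cite{EH}, \cite{FJP} and \cite{Farkas}, these components are of general type for $g=19,20$ and $g\geq22$.

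Both theorems rest on a computation of coherent cohomology on $X$ (Theorem \ref{coh}). Its simplest case says that, for $k\geq4$ and $\rho\geq0$, the locus $X$ is non-empty, is irreducible if $\rho>0$, and satisfies $H^q(\O_X)=0$ for $0<q<\rho$. So the existence conjecture of Bertram, Feinberg and Mukai is obtained along the way.

The difficulty is that $X$ may have codimension as large as $3g-7$ in $M_C(2,K_C)$, so a resolution of $\O_X$ is very long. We reach $X$ by adding one section at a time. Each step is the projectivization of a complex of rank zero, and its direct images are given by Eagon-Northcott complexes, in the form studied by Jiang \cite{Jiang}. This gives a global substitute for the resolution of J\'ozefiak, Pragacz and Weyman \cite{JPW}. Apart from $\O$, its terms are direct summands of
$$
\Theta^{-j}\otimes R^{\otimes r}[n],\qquad j\geq1,\quad n\leq\binom{k+1}{2},\quad r\leq\frac{(k+1)^2}{4},
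$$
where $R$ is the cohomology of the Poincar\'e bundle and $\Theta=(\det R)^{-1}$. The inequality $\rho\geq0$ forces $r<2g-2$. In that range we prove that $\Theta^{-j}\otimes R^{\otimes r}$ has no cohomology below degree $3g-3$. The tools for this are Teleman's Borel-Weil-Bott theorem \cite{Tel1} and his quantization method \cite{Tel2}, \cite{TW}. They have been used in a similar way to study derived categories of moduli of bundles, see for instance \cite{LM}.

\section{Cohomology on the moduli stack of bundles}\label{stack}

In this section $C$ is any curve of genus $g\geq3$. Let $\fB$ be the stack of rank two bundles $E$ on $C$ with an isomorphism $\wedge^2E\cong K_C$. A theta characteristic identifies it with the stack of $SL_2$-bundles. Let $\fM\subset\fB$ be the semistable locus. Direct image from $\fM$ to $M_C(2,K_C)$ is exact and preserves coherence, so the usual finiteness and base change theorems hold on $\fM$ and on its closed substacks.

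Let $\U$ be the universal bundle on $C\times\fB$, let $\U_x\cong\U_x^\vee$ be its restriction to $\{x\}\times\fB$, and let $\pi$ be the projection to $\fB$. Set
$$
R=\RR\pi_*\U,\qquad \Theta=(\det R)^{-1}.
$$
Serre duality on $C$ gives $R^\vee\cong R[1]$. The line bundle $\Theta$ has level one and descends to an ample line bundle on $M_C(2,K_C)$, and $\omega_\fB=\Theta^{-4}$ (see \cite{DN}, \cite{TW}). We use the following case of \cite[Theorem 3]{Tel1}.

\begin{theorem}[Teleman]\label{BWB}
Let $l\geq0$, let $x_1,\dots,x_t$ be distinct points, and let $F=\Theta^l\otimes\bigotimes_iS^{a_i}\U_{x_i}$. If $l+2$ divides some $a_i+1$, then $F$ is acyclic on $\fB$. Otherwise its cohomology lies in the single degree $\sum_i\lfloor a_i/(l+2)\rfloor$, and for $l=0$ it is one-dimensional.
\end{theorem}

Here and below, \emph{acyclic} means that all cohomology vanishes, including $H^0$. A \emph{bundle of type $(l,r)$} is a bundle $\Theta^l\otimes\U_{x_1}\otimes\dots\otimes\U_{x_r}$, where the points need not be distinct.

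We need the Hecke correspondence at a point $y\in C$. Let $\fP$ be the stack of pairs $(E,\ell)$, with $\ell$ a line in $E_y$. It has two $\PP^1$-bundle structures,
$$
p(E,\ell)=E,\qquad p'(E,\ell)=E'=\ker(E\to E_y/\ell).
$$
Put $M=\U_y/\ell$. Then $\omega_p=M^{-2}$ and $\omega_{p'}=M^2$. The line bundle $\Theta^l\otimes M^a$ has degree $a$ on the fibres of $p$ and degree $l-a$ on those of $p'$.

The next lemma is known \cite[\S1]{TW}. We include a proof by Bott reflections.

\begin{lem}\label{negative}
A bundle of type $(l,r)$ with $l<0$ is acyclic on $\fB$.
\end{lem}

\begin{proof}
Call the bundle $F$. Choose $y$ different from the $x_i$, so that each $\U_{x_i}$ is a pull-back under both $p$ and $p'$. We show by induction on $q$ that $H^q(\fP,F\otimes M^a)=0$ for all $a$. This is clear for $q<0$.

One of the degrees $a$ and $l-a$ is negative. Call it $d$, and let $f\in\{p,p'\}$ be the corresponding projection. If $d=-1$, the direct image under $f$ vanishes. If $d\leq-2$, then
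$$
\RR f_*(F\otimes M^a)\cong\RR f_*(F\otimes M^a\otimes\omega_f^{d+1})[-1],
$$
and the inductive hypothesis applies. The lemma is the case $a=0$.
\end{proof}

\begin{lem}\label{quant}
Let $F$ be a bundle of type $(l,r)$ with $r<2g-2$.

a) If $l\geq-2$, then $H^q(\fB,F)\cong H^q(\fM,F)$ for all $q$.

b) For every $l$, the space $H^q(\fM,F)$ is dual to $H^{3g-3-q}(\fM,F^\vee\otimes\Theta^{-4})$.
\end{lem}

\begin{proof}
We use the weight argument of \cite{Tel2} and \cite[\S1]{TW}. For $e\geq0$, let $\fS_e$ be the stack of extensions
\begin{equation}\label{extension}
0\to L\to E\to K_CL^{-1}\to0,\qquad \chi(L)=e.
\end{equation}
Let $\CC^*$ act on the split extensions with weight $1$ on $L$ and weight $-1$ on $K_CL^{-1}$. Over the Picard stack, $\fS_e$ is the quotient of one vector bundle of weight $2$ by another. Taking direct images to the Picard stack can therefore only lower weights. Hence a bundle on $\fS_e$ whose weights are all negative is acyclic.

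Now suppose that $\fS_e$ is closed in a smooth stack, with normal bundle $N$ of rank $c$ and weight $-2$. The local cohomology sheaf of a bundle $G$ along $\fS_e$ is filtered by the bundles $G\otimes\det N\otimes S^iN$, $i\geq0$. So removing $\fS_e$ does not change the cohomology of $G$, provided all weights of $G$ are less than $2c$.

a) The complement of $\fM$ in $\fB$ is stratified by the $\fS_e$ with $e\geq1$. The normal space is $H^1(K_CL^{-2})$, so $c=g-1+2e$, and only finitely many strata affect a given $H^q$. Since $\Theta^{-1}$ has weight $2e$, the weights of $F$ are at most $4e+r<2c$.

b) In $p^{-1}(\fM)$ consider the locus where $E'$ is unstable. It consists of the extensions (\ref{extension}) with $e=0$ and $\ell=L_y$. Thus it is a copy of $\fS_0$, with normal space $H^1(K_CL^{-2}(-y))$, and $c=g$. Its complement is a $\PP^1$-bundle over the stack of stable bundles with determinant $K_C(-y)$. This complement is a $\mu_2$-gerbe over a smooth projective variety of dimension $3g-2$, so Serre duality holds on it.

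The bundles $F$ and $F^\vee\otimes\Theta^{-4}\otimes\omega_p$ have weights at most $r+2<2g$ on $\fS_0$. Hence they are in Serre duality on $p^{-1}(\fM)$ as well. Finally, $\RR p_*\O=\O$ and $\RR p_*\omega_p=\O[-1]$.
\end{proof}

\begin{prop}\label{vanishing}
Let $j\geq1$ and $x,y\in C$.

a) If $r<2g-2$, then $H^q(\fM,\Theta^{-j}\otimes R^{\otimes r})=0$ for $q<3g-3$.

b) If $r+2<2g-2$, then $H^q(\fM,\Theta^{-j}\otimes R^{\otimes r}\otimes\U_x\otimes\U_y)=0$ for $q<3g-4$.
\end{prop}

\begin{proof}
First let $F$ be a bundle of type $(-j,r')$, with $r'<2g-2$, involving exactly $t$ distinct points. We claim that
\begin{equation}\label{fibre}
H^q(\fM,F)=0\qquad\text{for } q<3g-3-(r'-t).
\end{equation}
For $j=1,2$ the bundle $F$ is acyclic, by Lemma \ref{negative} and Lemma \ref{quant} a). The case $j=3$ is dual to $j=1$. Let $j\geq4$, and let $n_1,\dots,n_t$ be the multiplicities of the points. By Theorem \ref{BWB} and Lemma \ref{quant} a), the cohomology of $F^\vee\otimes\Theta^{-4}$ lies in degrees at most
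$$
\sum\lfloor n_i/2\rfloor\leq\sum(n_i-1)=r'-t.
$$
Lemma \ref{quant} b) now gives (\ref{fibre}).

Let $\K$ be the derived direct image on $C^r$ of the bundle $\Theta^{-j}\otimes\U^{\boxtimes r}$ on $C^r\times\fM$, tensored with $\U_x\otimes\U_y$ in case b). It is a perfect complex, and by the K\"unneth formula its hypercohomology is the cohomology in the statement. Put $N=3g-3$ in case a) and $N=3g-4$ in case b). Stratify $C^r$ according to the coincidences among the points, including $x$ and $y$ in case b). By (\ref{fibre}), on a stratum of codimension $c$ the derived fibres of $\K$ vanish in degrees less than $N-c$.

Let $\mathcal H^q(\K)$ be the lowest non-zero cohomology sheaf. Let $\eta$ be the generic point of a component of its support, of codimension $c$. Then $\Ext^q(\CC(\eta),\K_\eta)\neq0$. By self-duality of the Koszul complex, the derived fibre at $\eta$ is non-zero in degree $q-c$. The stratum containing $\eta$ has codimension at most $c$, so $q-c\geq N-c$. Thus $\K$, and hence its hypercohomology, lies in degrees $\geq N$.
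\end{proof}

\begin{lem}\label{levelzero}
On $\fM$ the following hold.

a) $H^*(\O)=\CC$, and $\U_x\otimes\U_y$ is acyclic for $x\neq y$.

b) The bundle $\ad\U_x\cong S^2\U_x$ has cohomology only in degree one, and the Kodaira-Spencer map $T_xC\to H^1(\ad\U_x)$ is an isomorphism.

c) The complex $\wedge^2R$ is acyclic.
\end{lem}

\begin{proof}
Theorem \ref{BWB} and Lemma \ref{quant} give a), and show that $H^*(\ad\U_x)$ is one-dimensional and lies in degree one. To see that the Kodaira-Spencer class is non-zero, restrict to a Hecke curve
$$
0\to E'\boxtimes\O_{\PP^1}\to\U\to\O_{\{x\}\times\PP^1}(-1)\to0,
$$
with $E'$ stable of determinant $K_C(-x)$. The first direct image of $\U\otimes\O_{\PP^1}(-1)$ on $C$ is a skyscraper sheaf of length one at $x$. If the family $\{\U_z\}_{z\in C}$ were trivial to first order at $x$, this sheaf would be free on the divisor $2x$. This proves b).

For c), let $\K$ be the derived direct image of $\U\boxtimes\U$ on $C\times C$. By a) it vanishes off the diagonal. Near a point of the diagonal it is a complex $\O\to\O$ in degrees $0$ and $1$. The derivative of its differential in the second variable is the Kodaira-Spencer class, so the differential vanishes simply along the diagonal. Thus $\K[1]$ is a line bundle on the reduced diagonal, with fibres $H^1(S^2\U_x)$. The exchange of the two factors acts trivially on it. So the anti-invariant part of $H^*(\fM,R\otimes R)$ is zero.
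\end{proof}

\section{Geometry of the Brill-Noether loci of a general curve}\label{local}

From now on $k\geq4$ and $\rho\geq0$. In particular $g\geq5$.

\begin{defin}\label{general}
The curve $C$ is called \emph{general} if:
\begin{itemize}
\item[(i)] the Petri map $S^2H^0(E)\to H^0(S^2E)$ is injective for every $E$ in $\fM$;
\item[(ii)] for every $a\geq1$, the line bundles of degree $g-1$ with $h^0\geq a$ form a locus of dimension at most $g-a^2$;
\item[(iii)] $C$ is not hyperelliptic and its canonical model is cut out by quadrics.
\end{itemize}
\end{defin}

These conditions define a dense open subset of $M_g$. For (i) this is Teixidor's theorem \cite[Theorem 1.1]{Te-Petri}, which includes the strictly semistable bundles. The other two are classical. We assume that $C$ is general.

Let $\fX\subset\fM$ be the reduced locus where $h^0\geq k$, and let $X$ be its image in $M_C(2,K_C)$. We do not yet know that it is non-empty. Let $\fX^\circ$ and $X^\circ$ be the open parts where $E$ is stable and $h^0(E)=k$. Then $\fX^\circ$ is a $\mu_2$-gerbe over $X^\circ$. We identify sheaves on $X^\circ$ with their pull-backs, which have the same cohomology.

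Let $\sigma_m:\fG_m\to\fM$ be the stack of pairs $(E,V)$, where $V\subset H^0(E)$ has dimension $m$. We also write $V$ for the tautological bundle. Put $\fG=\fG_k$ and $\sigma=\sigma_k$.

We recall Mukai's description of these loci \cite[\S\S1, 5]{Mukai-BN}. For an effective divisor $D$ of large degree, the bundles
$$
\A=\pi_*\U(D),\qquad \B=\pi_*(\U/\U(-D))
$$
on $\fM$ are Lagrangian subbundles of $\pi_*(\U(D)/\U(-D))$ for the residue pairing. Their fibres at $E$ meet in $H^0(E)$, and $R\cong[\A\to\B^\vee]$. On a smooth chart near a bundle $E$ with $h^0(E)=h$, this complex reduces to a symmetric $h\times h$ matrix vanishing at $E$. The differential of the matrix is dual to the Petri map. By (i), the matrix defines a \emph{smooth} map from the chart to the space $\Sigma_h$ of symmetric forms on $\CC^h$.

Locally, therefore, $\fG_m$ is the pull-back of
$$
G_{m,h}=\{(\phi,V):\ \phi\in\Sigma_h,\ V\subset\ker\phi\}.
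$$
This is the total space of $S^2Q^\vee$ over $\operatorname{Gr}(m,h)$, where $Q=\CC^h/V$. Hence $\fG_m$ is smooth of pure dimension $3g-3-\binom{m+1}2$. Likewise $\fX$ is locally the pull-back of the variety of forms of corank at least $k$, which is normal with rational singularities \cite[\S6.3]{Weyman}. So $\fX$ is Cohen-Macaulay of pure dimension $\rho$, and
\begin{equation}\label{rational}
\RR\sigma_*\O_\fG=\O_\fX.
\end{equation}
By Boutot's theorem on reductive quotients \cite{Boutot}, $X$ is normal with rational singularities too. The variety $X^\circ$ is smooth, with normal bundle sequence
\begin{equation}\label{normal}
0\to T_{X^\circ}\to R^1\pi_*\ad\U\to S^2V^\vee\to0.
\end{equation}

\begin{lem}\label{codim}
The open sets $\fX^\circ\subset\fX$ and $X^\circ\subset X$ are dense. If $g\geq12$, their complements have codimension at least $5$.
\end{lem}

\begin{proof}
The locus where $h^0>k$ has codimension $k+1\geq5$ in $\fX$, and also in the stable part of $X$.

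A strictly semistable $E$ is an extension (\ref{extension}) with $e=0$. Put $a=h^0(L)$ and $b=\max(k-a,0)$. Then $h^0(E)\geq k$ if and only if the coboundary map, a symmetric form on $H^0(K_CL^{-1})$, has corank at least $b$. So $b\leq a$ and $a\geq2$, while $a^2\leq g$ by (ii). By (i), applied to $L\oplus K_CL^{-1}$, the linear map from extension classes to symmetric forms is surjective. Since $\dim\fS_0=2g-2$, these extensions form a stack of dimension at most
$$
d_a=2g-2-a^2-\binom{b+1}2.
$$
From $\binom{k+1}2\leq\binom{a+1}2+ab+\binom{b+1}2$ and $ab\leq a^2$ we get
$$
\rho-d_a\geq g-1-\binom{a+1}2.
$$
The right side is $g-4$ for $a=2$ and $g-7$ for $a=3$, and it is always at least $\binom a2-1$. So it is positive, and at least $5$ if $g\geq12$. The corresponding points $L\oplus K_CL^{-1}$ of $X$ form a set of dimension at most $g-a^2\leq d_a$.
\end{proof}

\begin{lem}\label{depth}
Let $g\geq12$. Restriction gives isomorphisms:

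a) $H^q(\fX,F)\cong H^q(\fX^\circ,F)$ for $q\leq3$ and any vector bundle $F$, and likewise on $C\times\fX$;

b) $H^q(\fG,S^2V)\cong H^q(X^\circ,S^2V)$ for $q\leq3$, and $H^0(\fG,S^2V^\vee)\cong H^0(X^\circ,S^2V^\vee)$.
\end{lem}

\begin{proof}
Let $Z=\fX\smallsetminus\fX^\circ$. By Lemma \ref{codim}, a maximal Cohen-Macaulay sheaf on $\fX$ has no local cohomology along $Z$ in degrees below $5$. This gives a), and it also applies to $\omega_\fX$.

For a vector bundle $F$ on $\fG$, duality gives
$$
\RR\sigma_*F=\RR\mathcal Hom_\fX\big(\RR\sigma_*(F^\vee\otimes\omega_\fG),\,\omega_\fX\big).
$$
Suppose that $R^i\sigma_*(F^\vee\otimes\omega_\fG)=0$ for $i>t$. Then $\RR\sigma_*F$ has no local cohomology along $Z$ in degrees below $5-t$, and restriction is an isomorphism for $q\leq3-t$. It suffices to show that we can take $t=0$ for $F=S^2V$, and $t=2$ for $F=S^2V^\vee$.

This can be checked on $G_{k,h}$, whose canonical bundle is $(\det Q)^{1-k}$. The cohomology to be computed is a sum of cohomologies of bundles
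$$
S_\nu Q\otimes(\det Q)^{1-k}\otimes F^\vee
$$
on $\operatorname{Gr}(k,h)$, where $\nu$ is a partition. We apply Bott's theorem \cite[\S4.1]{Weyman}: add $(h-1,\dots,0)$ to the weight; a repetition gives an acyclic bundle, and otherwise the cohomological degree is the number of inversions. The first $h-k$ entries are positive and strictly decreasing. The last $k$ entries are
$$
(k-1,\dots,1,-2)\quad\text{if }F=S^2V,\qquad (k+1,k-2,\dots,0)\quad\text{if }F=S^2V^\vee.
$$
Assume there is no repetition. In the first case the first $h-k$ entries are at least $k$, and there is no inversion. In the second case they are at least $k-1$, and there are at most two inversions.
\end{proof}

\section{Cohomology of the Brill-Noether loci}\label{cohomology}

This section is devoted to the following theorem.

\begin{theorem}\label{coh}
Let $C$ be general, $k\geq4$ and $\rho\geq0$.
\begin{enumerate}
\item The locus $X^\circ$ is non-empty. If $\rho>0$, then $X$ is irreducible and $H^q(X,\O_X)=0$ for $0<q<\rho$.
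\item If $\rho\geq3$, then $H^q(\fM,\U_x\otimes\U_y)\to H^q(\fX,\U_x\otimes\U_y)$ is an isomorphism for all $x,y\in C$ and $q\leq\rho-2$.
\item If $\rho\geq3$, then $H^q(\fG,S^2V)=0$ for $q<\rho$, and $H^q(\fG,S^2V^\vee)=0$ for $q<\rho-2$.
\end{enumerate}
\end{theorem}

The proof has three steps:
\begin{itemize}
\item we compare direct images from $\fG_m$ with direct images from $\fG_{m-1}$;
\item we iterate from $\fG_k$ down to $\fG_0=\fM$, and bound the terms that appear;
\item we apply Proposition \ref{vanishing} to these terms.
\end{itemize}

Let $\fH_m$ be the stack of flags $V\subset V'\subset H^0(E)$, with $\dim V=m-1$ and $\dim V'=m$. It is a $\PP^{m-1}$-bundle over $\fG_m$. Let $f:\fH_m\to\fG_{m-1}$ be the other projection, and put $\O(-1)=V'/V$.

On $\fG_{m-1}$, the bundle $V$ is a subbundle of both Lagrangians $\A$ and $\B$. The pairing therefore induces a complex in degrees $0$ and $1$,
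$$
R'=[\A/V\to(\B/V)^\vee],\qquad \det R'=\Theta^{-1}\otimes(\det V^\vee)^2.
$$
It is quasi-isomorphic to the complex $V\to\A\to\B^\vee\to V^\vee$ in degrees $-1,\dots,2$. So $R'$ and $R'^\vee$ have filtrations whose graded pieces are, respectively,
\begin{equation}\label{pieces}
V[1],\ R,\ V^\vee[-2]\qquad\text{and}\qquad V[2],\ R[1],\ V^\vee[-1].
\end{equation}
The next lemma is a case of the generalized Serre theorem of \cite{Jiang}.

\begin{lem}\label{serre}
We have $\RR f_*\O(d)=S^d(R'^\vee)$ for $d>0$, and $\RR f_*\O(d)=S^{-d}R'\otimes\det R'[1]$ for $d<0$. The cone of the natural map $\O\to\RR f_*\O$ is $\det R'[1]$.
\end{lem}

\begin{proof}
Let $N$ be the common rank of $\A/V$ and $\B/V$. In the bundle of lines $\PP(\A/V)$, the stack $\fH_m$ is the zero locus of $\O(-1)\to(\B/V)^\vee$. Since
$$
\dim\fH_m=\dim\fG_m+m-1=\dim\fG_{m-1}-1,
$$
it has codimension $N$. So $\O_{\fH_m}(d)$ is resolved by the Koszul complex, with terms $\wedge^i(\B/V)\otimes\O(d-i)$, $0\leq i\leq N$.

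For $d>0$ these terms have only zeroth direct images, which form the complex $S^d(R'^\vee)$. For $d<0$ they have only top direct images, which form $S^{-d}R'\otimes\det R'[1]$. For $d=0$ only $i=0$ and $i=N$ contribute.
\end{proof}

A \emph{term of type $(j,\lambda,r,n)$} on $\fG_m$ is a complex
$$
\Theta^{-j}\otimes S_\lambda V^\vee\otimes P[n],
$$
where $\lambda=(\lambda_1\geq\dots\geq\lambda_m)$ is a sequence of integers and $P$ is the pull-back of a direct summand of $R^{\otimes r}$. A complex is \emph{built} from given complexes if it is obtained from them by finitely many extensions, with no further shifts.

\begin{lem}\label{step}
Consider a term of type $(j,\lambda,r,n)$ on $\fG_m$, and put $d=\lambda_m$. Its direct image on $\fM$ is built from direct images of terms on $\fG_{m-1}$, whose types $(j',\lambda',r',n')$ are of the following two kinds:
\begin{align*}
&\text{\rm(A), if }d\geq0:&&j'=j,&&\lambda'_i=\lambda_i+\epsilon_i,&&n'=n+2a+b-c,&&\epsilon_i\geq-a;\\
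&\text{\rm(B), if }d\leq0:&&j'=j+1,&&\lambda'_i=\lambda_i+2+\epsilon_i,&&n'=n+1+a-2c,&&\epsilon_i\geq-1.
\end{align*}
In both cases $1\leq i\leq m-1$, the integers $a,b,c$ are non-negative, and
$$
a+b+c=|d|,\qquad r'=r+b,\qquad \sum\epsilon_i=c-a,\qquad\sum|\epsilon_i|\leq a+c.
$$
\end{lem}

\begin{proof}
Put $\bar\lambda=(\lambda_1,\dots,\lambda_{m-1})$. By the Borel-Weil theorem, $S_\lambda V'^\vee$ is the derived direct image on $\fG_m$ of the bundle $S_{\bar\lambda}V^\vee\otimes\O(d)$ on $\fH_m$. We push the latter forward by $f$ instead, using Lemma \ref{serre} and (\ref{pieces}). The complex $\RR f_*\O(d)$ is built from
\begin{align*}
&S^aV\otimes\wedge^bR\otimes\wedge^cV^\vee\,[2a+b-c]&&\text{if }d\geq0,\\
&\Theta^{-1}\otimes(\det V^\vee)^2\otimes\wedge^aV\otimes S^bR\otimes S^cV^\vee\,[1+a-2c]&&\text{if }d\leq0,
\end{align*}
with $a+b+c=|d|$. It remains to recall that every irreducible summand of $S_{\bar\lambda}V^\vee\otimes W$ has highest weight $\bar\lambda+\epsilon$, for some weight $\epsilon$ of the representation $W$.
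\end{proof}

\begin{prop}\label{terms}
Let $F$ be one of the bundles $\O$, $S^2V$, $S^2V^\vee$ on $\fG$. Then $\RR\sigma_*F$ is built from terms $\Theta^{-j}\otimes P[n]$ on $\fM$, with $j\geq0$ and $P$ a direct summand of $R^{\otimes r}$, as in the following table:
$$
\renewcommand{\arraystretch}{1.4}
\begin{array}{c|c|c|c}
F&\text{terms with }j=0&n\text{ is at most}&r\text{ is at most}\\ \hline
\O&\O&\binom{k+1}2&(k+1)^2/4\\
S^2V&\text{none}&\binom{k+1}2&(k+1)^2/4+2\\
S^2V^\vee&\wedge^2R[2]&\binom{k+1}2+2&(k+1)^2/4+2
\end{array}
$$
For $F=\O$, the cone of the natural map $\O_\fM\to\RR\sigma_*\O$ is built from the terms with $j\geq1$.
\end{prop}

\begin{proof}
We start from $j=r=n=0$ and $\lambda=(0,\dots,0)$, $(0,\dots,0,-2)$ or $(2,0,\dots,0)$, and apply Lemma \ref{step} $k$ times. The terms with $j=0$ come from steps (A) only. This gives the second column and the last assertion.

Suppose that $\lambda_i\geq0$ for $i<m$, as is the case at the start. A step (A) gives $\lambda'_i\geq\lambda_i-d\geq0$. A step (B) gives $\lambda'_i\geq1$. It follows that two steps (B) are never consecutive. It also follows that $d=0$ in every step (B), except in the first step for $S^2V$, where $d=-2$.

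We follow the two quantities
$$
w=n+\sum_i(\lambda_i-2j),\qquad v=r+\sum_i|\lambda_i-2j|,
$$
whose final values are $n$ and $r$. If $j$ denotes the value before the step, Lemma \ref{step} gives
\begin{align*}
&\text{(A)}&&w'-w=2j-c\leq2j,&&v'-v\leq d-|d-2j|\leq2j;\\
&\text{(B)}&&w'-w=2j+1-d-c\leq2j+1-d,&&v'-v\leq-d-|d-2j|=-2j.
\end{align*}

Now let $j\geq1$ be the final value. The steps (B) are taken at the values $0,\dots,j-1$. At least one step (A) is taken at each of the values $1,\dots,j-1$. This leaves $u=k+1-2j\geq0$ further steps (A), taken at values at most $j$. Altogether, the steps (A) increase each of $w$ and $v$ by at most $j(j-1)+2ju$.

For $F=\O$ we start from $w=v=0$, and we obtain
\begin{align*}
n&\leq j^2+j(j-1)+2ju=\binom{k+1}2-\binom u2,\\
r&\leq-j(j-1)+j(j-1)+2ju=2j(k+1-2j)\leq\frac{(k+1)^2}4.
\end{align*}
For $S^2V^\vee$ we start from $w=v=2$. For $S^2V$ we start from $w=-2$ and $v=2$, and the first step adds an extra $-d=2$ to the bound on $w$. This gives the table.
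\end{proof}

\begin{proof}[Proof of Theorem \ref{coh}]
We have
$$
2g-2-\frac{(k+1)^2}4=\frac{(k+1)(k-3)}{12}+\frac{2\rho}3.
$$
This number is positive, and it exceeds $2$ when $\rho\geq3$. So Proposition \ref{vanishing} applies to all the terms with $j\geq1$ that we need.

Let $\mathcal C$ be the cone of $\O_\fM\to\O_\fX$. By (\ref{rational}), Proposition \ref{terms} and Proposition \ref{vanishing} a), we have $H^q(\fM,\mathcal C)=0$ for $q<3g-3-\binom{k+1}2=\rho$. Hence
$$
H^q(\fM,\O)\to H^q(\fX,\O)=H^q(X,\O_X)
$$
is bijective for $q<\rho$ and injective for $q=\rho$. By Lemma \ref{levelzero} a), $X$ is non-empty, and it is connected if $\rho>0$. As $X$ is normal and $X^\circ$ is dense, this proves (1).

By Proposition \ref{vanishing} b), the complex $\mathcal C\otimes\U_x\otimes\U_y$ has no cohomology below degree $\rho-1$. This gives (2). Part (3) follows in the same way from the last two rows of the table, because $\wedge^2R$ is acyclic by Lemma \ref{levelzero} c).
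\end{proof}

\section{The Fourier-Mukai transform}\label{transform}

In the rest of the paper we assume that
$$
C\text{ is general},\qquad g\geq12,\qquad k\geq4,\qquad\rho\geq4.
$$
We regard $\U_x$ as a bundle on the gerbe $\fX^\circ$, that is, as a twisted bundle on $X^\circ$. For odd $k$ the twist can be removed, since $\U\otimes\det V^\vee$ descends to $C\times X^\circ$. The bundle $\ad\U$ always descends.

\begin{theorem}\label{FM}
The bundles $\U_x$ on $\fX^\circ$ have the following properties.
\begin{itemize}
\item[i)] If $x\neq y$, then $\Ext^q(\U_x,\U_y)=0$ for $q\leq2$.
\item[ii)] $\Hom(\U_x,\U_x)=\CC$ and $\Ext^2(\U_x,\U_x)=0$.
\item[iii)] The Kodaira-Spencer map $T_xC\to\Ext^1(\U_x,\U_x)$ is an isomorphism.
\end{itemize}
Thus $C$ parametrizes pairwise non-isomorphic simple bundles, and this family is the universal deformation of each of its members.
\end{theorem}

\begin{proof}
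By Lemma \ref{depth} a) and Theorem \ref{coh} (2), these groups can be computed on $\fM$. There they are given by Lemma \ref{levelzero}.
\end{proof}

\begin{rem}\rm
For $g=11$ and $k=7$, the space $\Ext^1(\U_x,\U_x)$ is the tangent plane to the K3 surface containing $C$ \cite{Mukai11}. In that case $\rho=2$. So the bound $q\leq\rho-2$ in Theorem \ref{coh} (2) marks the point at which the K3 surface appears.
\end{rem}

\begin{cor}\label{leray}
For every line bundle $N$ on $C$ and every $q\leq2$, multiplication by the Kodaira-Spencer class gives an isomorphism
$$
H^{q-1}(C,T_C\otimes N)\cong H^q(C\times X^\circ,\ad\U\otimes N).
$$
\end{cor}

\begin{proof}
By Lemma \ref{depth} a) we may work on $C\times\fX$. By Theorem \ref{coh} (2), Lemma \ref{levelzero} b) and base change, the zeroth and second direct images of $\ad\U$ on $C$ vanish. The Kodaira-Spencer map identifies the first direct image with $T_C$. Now apply the Leray spectral sequence.
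\end{proof}

\section{Deformations and the Torelli theorem}\label{torelli}

The constructions of \S\ref{local} work over the base $B$ of a Kuranishi family of $C$. After shrinking $B$, the local maps to $\Sigma_h\times B$ are smooth, so the stacks $\fX$ form a flat family. Taking invariants under a reductive group preserves flatness and commutes with base change. So the varieties $M_{C_b}(2,K_{C_b},s)$ form a flat projective family over $B$. This defines the natural map in the following statement.

\begin{theorem}\label{main}
Let $C$ be a general curve of genus $g\geq12$. Assume that $k\geq4$ and $\rho\geq4$.
\begin{enumerate}
\item The natural map from the Kuranishi space of $C$ to the Kuranishi space of $X$ is an isomorphism.
\item If $C'$ is another general curve of genus $g$ and $M_{C'}(2,K_{C'},s)\cong X$, then $C'\cong C$.
\end{enumerate}
\end{theorem}

The first order deformations of the normal variety $X$ are classified by $\Ext^1(\Omega_X,\O_X)$. Since $X$ is Cohen-Macaulay and $X\smallsetminus X^\circ$ has codimension at least $5$, this space equals $H^1(X^\circ,T_{X^\circ})$. So the differential of the map in (1) is the Kodaira-Spencer map
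$$
\kappa:H^1(C,T_C)\to H^1(X^\circ,T_{X^\circ}).
$$

\begin{lem}\label{bound}
We have $h^1(X^\circ,T_{X^\circ})\leq3g-3$.
\end{lem}

\begin{proof}
By Lemma \ref{depth} b) and Theorem \ref{coh} (3), $H^0(X^\circ,S^2V^\vee)=0$. By (\ref{normal}), $H^1(T_{X^\circ})$ therefore injects into $H^1(X^\circ,R^1\pi_*\ad\U)$. As $\pi_*\ad\U=0$, the latter is $H^2(C\times X^\circ,\ad\U)$. By Corollary \ref{leray} this is $H^1(C,T_C)$.
\end{proof}

Next we relate the Hodge groups of $C$ and of $X^\circ$, using the second Chern class as in \cite{MN}. Put $Y=C\times X^\circ$. Write the Atiyah class of the projective bundle $\PP(\U)$ as
$$
\alpha=\alpha_C+\alpha_X\in H^1(Y,\ad\U\otimes K_C)\oplus H^1(Y,\ad\U\otimes\Omega^1_{X^\circ}).
$$
Up to sign, $\alpha_C$ is the Kodaira-Spencer class of Corollary \ref{leray}, and $\alpha_X$ is the first map in (\ref{normal}). The class $c=\operatorname{tr}(\alpha^2)\in H^2(Y,\Omega^2_Y)$ is a non-zero multiple of $c_2(\ad\U)$. Define
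$$
\gamma:H^q(C,\Omega_C^p)\to H^{q+1}(X^\circ,\Omega^{p+1}),\qquad\gamma(\eta)=\int_C\eta\wedge c.
$$

\begin{prop}\label{ivhs}
a) The map $\gamma:H^1(\O_C)\to H^2(X^\circ,\Omega^1)$ is an isomorphism.

b) For $\xi\in H^1(T_C)$ and $\omega\in H^0(K_C)$ we have $\kappa(\xi)\ctr\gamma(\omega)=\pm\gamma(\xi\ctr\omega)$.

c) The map $\kappa$ is an isomorphism, and $\gamma$ is injective on $H^0(K_C)$.
\end{prop}

\begin{proof}
a) The dual of (\ref{normal}) is
$$
0\to S^2V\to\pi_*(\ad\U\otimes K_C)\to\Omega^1_{X^\circ}\to0.
$$
By Lemma \ref{depth} b) and Theorem \ref{coh} (3), $H^q(X^\circ,S^2V)=0$ for $q\leq3$. Also $R^1\pi_*(\ad\U\otimes K_C)=0$. Together with Corollary \ref{leray}, this gives isomorphisms
$$
H^1(\O_C)\longrightarrow H^2(Y,\ad\U\otimes K_C)\longrightarrow H^2(X^\circ,\Omega^1).
$$
Up to sign, the first is $\eta\mapsto\eta\alpha_C$ and the second is $\varphi\mapsto\int_C\operatorname{tr}(\varphi\,\alpha_X)$. The only component of $c$ that contributes to $\gamma(\eta)$ is $2\operatorname{tr}(\alpha_C\alpha_X)$. So the composite is $\pm\gamma/2$.

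b) The bundle $\PP(\U)$ extends to the first order deformation of $Y$ with class $\xi+\kappa(\xi)$. Hence $(\xi+\kappa(\xi))\ctr\alpha=0$, and so $(\xi+\kappa(\xi))\ctr c=0$. Contraction is a derivation, and therefore
$$
\xi\ctr(\omega\wedge c)+\kappa(\xi)\ctr(\omega\wedge c)=(\xi\ctr\omega)\wedge c.
$$
The first summand has no factor $\Omega^1_C$, so its integral over $C$ is zero. Integrating the other two terms gives b).

c) If $\kappa(\xi)=0$, then a) and b) give $\xi\ctr\omega=0$ for all $\omega$. By Noether's theorem $\xi=0$. So $\kappa$ is injective, and it is bijective by Lemma \ref{bound}. If $\gamma(\omega)=0$, then $\xi\ctr\omega=0$ for all $\xi$. So every $\xi$ annihilates $\omega^2\in H^0(K_C^2)$, and $\omega=0$.
\end{proof}

To reconstruct $C$ we need an intrinsic description of $\gamma(H^0(K_C))$. Let $\wt X\to X$ be any projective resolution which is an isomorphism over $X_{\rm reg}$. Let $N$ be the image of the restriction map $H^1(\wt X,\Omega^2)\to H^1(X^\circ,\Omega^2)$.

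\begin{lem}\label{intrinsic}
We have $N=\gamma(H^0(K_C))$.
\end{lem}

\begin{proof}
The bundle $\ad\U$ extends to a coherent sheaf on $C\times\wt X$. So the class $c$ extends, and $\gamma(H^0(K_C))\subset N$. By Proposition \ref{ivhs} c) it suffices to show that $\dim N\leq g$.

Let $W$ be the kernel of $H^3(\wt X,\CC)\to H^3(X^\circ,\CC)$. By \cite[Corollaire 8.2.8]{Deligne}, it is spanned by Gysin images from resolutions of the components of $\wt X\smallsetminus X^\circ$. Thus $W$ is a sub-Hodge structure, and $W^{p,q}$ maps to zero in $H^q(X^\circ,\Omega^p)$.

Conversely, take a class in $H^{p,q}(\wt X)$, $p+q=3$, which maps to zero in $H^q(X^\circ,\Omega^p)$. Let $Z$ be a general linear section of $X$ of dimension $4$. By Lemma \ref{codim}, it is a smooth projective subvariety of $X^\circ$. The class vanishes in $H^q(Z,\Omega^p_Z)$, hence in $H^3(Z,\CC)$. The map $H^3(X^\circ,\CC)\to H^3(Z,\CC)$ is injective, by the Lefschetz theorem for smooth quasi-projective varieties \cite[Part II, \S1.2]{GM}. So the class lies in $W$.

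Hodge symmetry for $H^3(\wt X,\CC)/W$ now gives $\dim N\leq h^2(X^\circ,\Omega^1)$. By Proposition \ref{ivhs} a) this number is $g$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
(1) Embed the Kuranishi space of $X$ in a smooth germ with the same tangent space. Since $B$ is smooth and $\kappa$ is bijective, the induced map from $B$ to this germ is an isomorphism. It factors through the Kuranishi space, which must therefore be the whole germ.

(2) By Lemma \ref{codim}, the cohomology in degrees $\leq3$ of a vector bundle on $X_{\rm reg}$ does not change upon restriction to $X^\circ$. So the subspace $N$ and the set
$$
\Gamma=\big\{[\theta]\in\PP H^1(X_{\rm reg},T_{X_{\rm reg}})\ :\ \theta\ctr N\subset H^2(X_{\rm reg},\Omega^1)\text{ has dimension }1\big\}
$$
depend only on the abstract variety $X$. By Proposition \ref{ivhs} and Lemma \ref{intrinsic}, $\kappa$ identifies $\Gamma$ with the set of classes $[\xi]\in\PP H^1(T_C)$ for which $\xi:H^0(K_C)\to H^1(\O_C)$ has rank one.

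We conclude by the classical argument with infinitesimal variations of Hodge structure \cite{CGGH}. By Noether's theorem, $H^1(T_C)=H^0(K_C^2)^\vee$ is the space of quadratic forms on $H^0(K_C)$ that annihilate the quadrics containing the canonical curve. Such a form has rank one exactly when it is the square of a point lying on all these quadrics. By condition (iii) of Definition \ref{general}, these are the points of $C$. So $\Gamma$, with its reduced structure, is the bicanonical model of $C$.
\end{proof}

\section{The Calabi-Yau case}\label{calabi}

We finally take $k=7$, so that $\rho=3g-31$. We polarize $X$ by $\Theta$. For moduli of polarized varieties with canonical singularities and trivial canonical sheaf we refer to \cite[Chapter 8]{Viehweg}.

\begin{theorem}\label{CY}
Let $C$ be a general curve of genus $g\geq12$. Then $M_C(2,K_C,5)$ is a Calabi-Yau variety of dimension $3g-31$. The assignment $C\mapsto M_C(2,K_C,5)$ maps $M_g$ birationally onto an irreducible component of the moduli space of polarized Calabi-Yau varieties.
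\end{theorem}

\begin{proof}
On $\fX^\circ$ we have $\Theta=(\det V^\vee)^2$. So (\ref{normal}) gives Mukai's formula \cite[\S5]{Mukai-BN}
$$
\omega_{X^\circ}=\Theta^{-4}\otimes(\det V^\vee)^{8}=\O_{X^\circ}.
$$
By Lemma \ref{codim} and normality, $\omega_X\cong\O_X$. Rational Gorenstein singularities are canonical, and Theorem \ref{coh} (1) gives the vanishing of intermediate cohomology. So $X$ is a Calabi-Yau variety.

The line bundle $\Theta$ extends over the Kuranishi family of $C$, and it does so uniquely because $H^1(\O_X)=0$. By Theorem \ref{main} (1), the deformations of the pair $(X,\Theta)$ are thus exactly those of $C$. Hence the classifying morphism, defined on the open set of general curves in $M_g$, has open image. It is injective by Theorem \ref{main} (2). So it is birational onto an irreducible component.
\end{proof}

\begin{rem}\rm
For $g=12$ there are no semistable bundles with eight sections, and no line bundles of degree $11$ with four sections. So $X=X^\circ$ is a smooth Calabi-Yau fivefold. Proposition \ref{ivhs} gives $h^{1,2}=12$ and $h^{4,1}=33$, and the proof of its part a), applied in degree one, gives $h^{1,1}=1$. This fivefold takes the place, in genus $12$, of Mukai's K3 surface in genus $11$.
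\end{rem}

\end{document}
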